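\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title{\bf Global regularity and the sharp mass threshold for one-dimensional quasilinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $iu_t+u_{xx}+u(|u|^2)_{xx}+a|u|^qu=0$ on the line and on the circle, with initial data of arbitrary size. First, for a class of quasilinear equations containing this one, we prove that a smooth solution cannot break down while it stays bounded. Next, we deduce global regularity for $2\le q<6$. For the critical exponent $q=6$ we show that all smooth solutions of mass $M$ are global if and only if $aM^2\le 8\pi^2/9$, equality included. Finally, we prove that a smooth solution of the one-dimensional Euler--Korteweg system persists as long as its density stays away from zero and infinity.
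\end{abstract}

\section{Introduction}

The subject of this paper is the Cauchy problem
\begin{equation}\label{nls}
iu_t+u_{xx}+u\,(|u|^2)_{xx}+a|u|^qu=0,\qquad u(0)=u_0,\qquad x\in\K,
\end{equation}
where $a\in\R$, $q>0$, and $\K$ is either $\R$ or $\T=\R/\mathbb Z$. Its solutions conserve the mass $M=\int|u|^2dx$ and the energy
\begin{equation}\label{energy}
E(u)=\frac12\int|u_x|^2dx+\frac14\int\big((|u|^2)_x\big)^2dx-\frac a{q+2}\int|u|^{q+2}dx .
\end{equation}
Equations of this type describe superfluid films and waves in plasmas, see \cite{K,BHS,CJS}.

The local theory of (\ref{nls}) and of related equations is well developed. We refer to \cite{P,LP,KPV,CJS,MMT} for the whole space and to \cite{FI1} for the circle. Much less is known for long times. Small localized solutions in higher dimensions were treated in \cite{BHS}. For cubic quasilinear Schr\"odinger flows on the line, Ifrim and Tataru \cite{IT3} proved local well-posedness for small data in $H^\sigma$, $\sigma>1$, and global existence for small data under structural assumptions which include a defocusing condition. On the circle, normal form methods give long but finite lifespans for small data \cite{FI2}. In the opposite direction, the virial identity produces blow-up for large $q$, see \cite{GCS,CJS}.

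For large data, the conservation laws control at best the $H^1$ norm, which lies below all of these local theories. To our knowledge it has been an open problem whether smooth solutions of (\ref{nls}) are global, even for $a\le0$, and on the circle even for small data. In particular, the orbital stability theorem of \cite{CJS} applies only for as long as the solution exists.

The variational structure of (\ref{energy}) is better understood. It rests on the sharp inequality of Sz.-Nagy \cite{N},
\begin{equation}\label{nagy}
\int_\R\rho^4dx\le\frac2{a_*}\Big(\int_\R\rho\,dx\Big)^2\int_\R\rho_x^2\,dx\quad(\rho\ge0),\qquad a_*=\frac{8\pi^2}9 .
\end{equation}
Equality holds for the compactly supported $C^1$ bump $v_*$ that solves $-v_*''+1=v_*^3$ on its support. Thus $q=6$ is the critical exponent. Zeng and Zhang \cite{ZZ} considered the critical energy with a trapping potential, in any dimension, and found that a minimizer exists even at the threshold, in contrast with the semilinear case. Their idea is to regard the last two terms of (\ref{energy}) as a functional of $\rho=|u|^2$, which is nonnegative up to and including the threshold. The term $\int|u_x|^2$ is then left over. Although it is of lower order under scaling, it forbids concentration.

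We use this idea to decide when (\ref{nls}) is globally regular. It gives an $H^1$ bound, and the remaining difficulty is to convert such a bound into smoothness. For this we introduce the auxiliary equation
\begin{equation}\label{gen}
z_t=i\,s(z)^2\big(z_{xx}+2\mu_z(z)\,z_x^2\big)+Z(z),\qquad z(0)=z_0:\K\to\C .
\end{equation}
Here $s>0$ and $\mu$ are real functions on $\C$, $Z$ is complex valued, and $\mu_z$ is the Wirtinger derivative. Equation (\ref{nls}) takes this form after a change of unknown. We put $H^\infty=\bigcap_kH^k(\K)$, and by a \emph{smooth solution} of (\ref{gen}) we mean one with $z_x$ continuous in time with values in $H^\infty$.

\begin{theorem}\label{t1}
Assume that $\log s$, $\mu$ and $Z$ are smooth and bounded on $\C$, together with all their derivatives. If $z_0'\in H^\infty$, then (\ref{gen}) has a unique smooth solution, and it is defined for all $t\in\R$. Moreover, if $\|z_x(t)\|_2\le R$ on $[0,T]$, then
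\begin{equation}\label{growth}
\log\big(e+\|z_{xx}(t)\|_2\big)\le Ce^{Ct}\log\big(e+\|z_0''\|_2\big),\qquad 0\le t\le T,
\end{equation}
where $C$ depends only on $R,s,\mu$ and $\|Z\|_{C^2}$. For $k\ge3$, the norm $\|z_x(t)\|_{H^{k-1}}$ is bounded on $[0,T]$ in terms of $k,T,R,s,\mu$, $\|Z\|_{C^k}$ and $\|z_0'\|_{H^{k-1}}$.
\end{theorem}

No smallness, sign condition, phase invariance or integrability is assumed. Combining Theorem \ref{t1} with the idea of \cite{ZZ}, we obtain our main result for (\ref{nls}).

\begin{theorem}\label{t2}
Let $k\ge3$ be an integer and $u_0\in H^k(\K)$. Let $q$ be a positive even integer, or any real number with $q\ge k-1$. Assume that
$$a\le0,\qquad\text{or}\qquad q<6,\qquad\text{or}\qquad q=6\ \text{ and }\ aM^2\le a_* .$$
Then (\ref{nls}) has a unique global solution $u\in L^\infty_{\rm loc}(\R;H^k)\cap C(\R;H^{k-1})$, and
$$\|u(t)\|_{H^1}\le C,\qquad\|u(t)\|_{H^2}\le\exp\big(Ce^{C|t|}\big)\qquad\text{for all }t\in\R .$$
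\end{theorem}

The mass critical semilinear equation has solutions which blow up at exactly the threshold mass \cite{Me}. Theorem \ref{t2} shows that (\ref{nls}) has none. The next theorem says that the threshold is sharp, and that blow-up just above it requires large data.

\begin{theorem}\label{t3}
Let $q=6$ and $a>0$.
\begin{itemize}
\item[\rm(i)] For each $R>0$ there is $\varepsilon>0$ such that the conclusion of Theorem \ref{t2} holds whenever $u_0\in H^k$, $\|u_0\|_{H^1}\le R$ and $aM^2\le(1+\varepsilon)a_*$.
\item[\rm(ii)] If $aM^2>a_*$, there is $u_0\in H^\infty$ of mass $M$ whose solution becomes unbounded in finite time.
\end{itemize}
\end{theorem}

On the line, part (ii) follows from the known virial argument \cite{GCS,CJS}. We give a localized proof, in the manner of \cite{OT}, which also covers the circle.

Theorem \ref{t1} applies as well to the Euler--Korteweg system of capillary fluids,
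\begin{equation}\label{ek}
\rho_t+(\rho v)_x=0,\qquad v_t+vv_x+g(\rho)_x=\Big(\kappa(\rho)\rho_{xx}+\frac12\kappa'(\rho)\rho_x^2\Big)_x ,
\end{equation}
where $g$ and $\kappa>0$ are smooth on $(0,\infty)$. Local solutions were constructed in \cite{BDD,BMM}, and the continuation criterion of \cite{BDD} requires control of $v_x$ and $\rho_{xx}$. Global solutions for small irrotational data in dimensions at least three were obtained in \cite{AH}. In one dimension we show that no derivative needs to be controlled.

\begin{theorem}\label{t4}
Let $\bar\rho>0$ be a constant, let $\rho_0-\bar\rho$ and $v_0$ belong to $H^\infty$, and let $\inf\rho_0>0$. Denote by $[0,T^*)$ the maximal interval on which (\ref{ek}) has a solution in this class. If $T^*<\infty$, then
$$\sup_{t<T^*}\big(\|\rho(t)\|_\infty+\|1/\rho(t)\|_\infty\big)=\infty .$$
If $g'>0$ and $\int_0^1\sqrt\kappa\,d\rho=\int_1^\infty\sqrt\kappa\,d\rho=\infty$, then $T^*=\infty$ for all such data.
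\end{theorem}

Several tools in the proof of Theorem \ref{t1} are borrowed. We use a gauge of Hasimoto type, as for Schr\"odinger maps \cite{CSU}, together with the usual change of variable that makes the leading coefficient constant. We use the interaction Morawetz identity of \cite{PV,CGT}. Its translated form, and its combination with corrected energies through a division of symbols, come from Ifrim and Tataru \cite{IT1,IT3}. The last step is a logarithmic argument in the spirit of \cite{BG}.

Two observations make these tools work for large data. First, if the gauge is taken with respect to the metric $s\,e^{2\mu}|dz|^2$, then all cubic terms of top order in the $H^2$ energy identity cancel exactly. Second, up to acceptable errors, the quartic terms that remain are time derivatives or products of two Morawetz quantities. This decomposition costs only one logarithm.

We write $\|\cdot\|_p$ for the norm of $L^p(\K)$, and $X\lesssim Y$ or $X=O(Y)$ for $|X|\le CY$. Expressions such as $s_x$ and $s_t$ denote derivatives of $s(z(t,x))$.

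Section \ref{s2} contains the proof of Theorem \ref{t1}. In Section \ref{s3} we reduce (\ref{nls}) to (\ref{gen}), bound the $H^1$ norm up to the threshold, and prove Theorem \ref{t2}. Masses above the threshold are treated in Section \ref{s4}, and the system (\ref{ek}) in Section \ref{s5}.

\section{The auxiliary equation: Proof of Theorem \ref{t1}.}\label{s2}

In this section we show that the $L^2$ norm of $z_x$ controls all higher norms. Since $\bar z(-t)$ solves an equation of the same form as (\ref{gen}), we only consider $t\ge0$.

\subsection{Local solutions.}

Set
$$w=e^\mu z_x,\qquad D_x=\partial_x+2i\im(\mu_zz_x),\qquad D_t=\partial_t+2i\im(\mu_zz_t).$$
Then $D_x(e^\mu f)=e^\mu(f_x+2\mu_zz_xf)$, and similarly for $D_t$. Hence $D_tw=D_x(e^\mu z_t)$. Equation (\ref{gen}) reads $e^\mu z_t=is^2D_xw+e^\mu Z$, and therefore
\begin{equation}\label{weq}
D_tw=iD_x(s^2D_xw)+D_x(e^\mu Z).
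\end{equation}
The following lemma is of a standard kind, compare \cite{LP,BDD}.

\begin{lemma}\label{local}
{\rm(i)} If $z_0'\in H^\infty$, then (\ref{gen}) has a smooth solution on a time interval whose length depends only on an upper bound for $\|z_0'\|_{H^2}$. Every smooth solution satisfies $\|z_x(t)\|_2\le Ce^{Ct}\|z_0'\|_2$.

{\rm(ii)} Solutions with $z_x\in L^\infty(0,T;H^2)$ are unique. For this it suffices that $Z$ be bounded and Lipschitz.
\end{lemma}

\begin{proof}
(i) Replace $i$ by $i+\epsilon$ in (\ref{gen}), and hence in (\ref{weq}), where $0<\epsilon\le1$. The resulting system is strongly parabolic. By the classical theory it has a smooth solution for as long as $\|z_x\|_{H^2}$ stays bounded. Let $\nabla=sD_x$ and $w_k=\nabla^kw$. We have
$$D_xs^2D_x=\nabla^2+s_x\nabla,\qquad[D_t,D_x]=-4i\mu_{z\bar z}\im(\bar z_xz_t).$$
It follows that $D_tw_k=(i+\epsilon)D_x(s^2D_xw_k)+R_k$, where $R_0=D_x(e^\mu Z)$ and
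$$R_{k+1}=\nabla R_k+\big((i+\epsilon)ss_{xx}+s_t/s\big)w_{k+1}+s[D_t,D_x]w_k .$$
By induction, $R_k$ is a sum of bounded functions of $z$ times products of one or more of the $w_j,\bar w_j$, in which every index is at most $k$ and the indices add up to at most $k+1$. The Gagliardo--Nirenberg inequalities give $\|R_k\|_2\le C_k(\|w\|_{W^{1,\infty}})\|w\|_{H^k}$. Also $\frac d{dt}\|w_k\|_2^2\le2\|R_k\|_2\|w_k\|_2$. The cases $k\le2$ give a lifespan independent of $\epsilon$, and the other cases bound every $H^k$ norm on that interval. We let $\epsilon\to0$ by local compactness. The bound on $\|z_x\|_2$ follows from (\ref{weq}), because $|R_0|\lesssim|w|$.

(ii) Let $z,\tilde z$ be two solutions with the same datum, and put $\delta=z-\tilde z$. By the equation and Gronwall's inequality, $\delta(t)\in L^2$. The first and second $x$-derivatives of both solutions are bounded, and $z_x^2-\tilde z_x^2=2z_x\delta_x-\delta_x^2$. So $\eta=e^{\mu(z)}\delta$ satisfies
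$$\eta_t=is(z)^2D_x^2\eta+O(|\delta|+|\delta_x|^2).$$
An integration by parts gives $\|\delta_x\|_4^2\le3\|\delta\|_2\|\delta_{xx}\|_\infty$. Hence $\frac d{dt}\int s^{-2}|\eta|^2dx\lesssim\|\eta\|_2^2$, and $\eta=0$.
\end{proof}

\subsection{Reduction to a cubic equation.}

From now on $z$ is a smooth solution with $\|z_x(t)\|_2\le R$. Until the last step of the proof of Theorem \ref{t1}, constants depend only on $R,s,\mu$ and $\|Z\|_{C^2}$.

Functions on $\T$ are regarded as periodic functions on $\R$. Let $L(t)=\int_0^1s^{-1}dx$ if $\K=\T$, and $L=1$ if $\K=\R$. We introduce the variables
$$y=Y(t,x)=\frac1{L(t)}\int_0^x\frac{dx'}s,\qquad\tau=\int_0^t\frac{dt'}{L(t')^2},$$
and, with $\nu=\mu+\frac12\log s$, the unknown
\begin{equation}\label{phi}
\phi=e^{\nu+i\Theta}z_x=s^{1/2}e^{i\Theta}w,\qquad\Theta(t,x)=2\int_0^x\im(\nu_zz_x)\,dx'.
\end{equation}
We also write
$$m=|\phi|^2,\qquad p=\im(\bar\phi\phi_y),\qquad f^h(\tau,y)=f(\tau,y+h).$$
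A \emph{coefficient of charge $k$} is a finite sum of functions $L^jF(z)e^{ik\Theta}$, where $F$ is bounded together with all its derivatives.

In the periodic case $\phi(\tau,y+1)=e^{i\vartheta}\phi(\tau,y)$ for some real $\vartheta=\vartheta(\tau)$, and a coefficient of charge $k$ gains the factor $e^{ik\vartheta}$. All integrands below are periodic in $y$, and integrals and norms are taken over one period. Put
$$N(\tau)=1+\|\phi_y\|_2,\qquad A(\tau)=1+\|\phi\|_\infty .$$
Since $\sup m^{3/2}\le C+\frac32\int m^{1/2}|m_y|$, we have
\begin{equation}\label{AN}
\|\phi\|_2\lesssim1,\qquad A^2\lesssim N,\qquad A^3\lesssim1+\|m_y\|_2 .
\end{equation}

\begin{lemma}\label{red}
There are real functions $B,V$, a real coefficient $c_0$ of charge $0$, and coefficients $c_1,c_2$ of charge $-2$ with the following properties. With $\cT=\partial_\tau-B\partial_y$ and $\beta=\re(c_1\phi^2)$,
\begin{gather}
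\cT\phi=i\phi_{yy}+(\beta+iV)\phi+G,\qquad|G|\lesssim|\phi|,\quad|G_y|\lesssim|\phi_y|+|\phi|^2,\label{model}\\
B_y=2\beta+O(1),\qquad V_y=c_0m_y+\re(c_2\phi\phi_y)+O(|\phi|+|\phi|^3).\label{BV}
\end{gather}
The functions $F$ in $c_0,c_1,c_2$ depend only on $s$ and $\mu$. Each coefficient $c$ of charge $k$ satisfies
\begin{equation}\label{coef}
|c|\lesssim1,\qquad|c_y|\lesssim|\phi|,\qquad|c_{yy}|+|\cT c-ikVc|\lesssim1+|\phi|^2+|\phi_y| .
\end{equation}
\end{lemma}

\begin{proof}
Let $\partial=s\partial_x=L^{-1}\partial_y$ and $b=s_zz_x$. Then $s_x=2\re b$ and $\Theta_x=2\im(\mu_zz_x)+s^{-1}\im b$, so that
$$sD_x\big(s^{-1/2}e^{-i\Theta}f\big)=s^{-1/2}e^{-i\Theta}(\partial-b)f,\qquad sD_x\big(s^{1/2}e^{-i\Theta}f\big)=s^{1/2}e^{-i\Theta}(\partial+\bar b)f .$$
Put $U=\Theta_t-2\im(\nu_zz_t)$. With time derivatives taken at fixed $x$, we get
$$s^{1/2}e^{i\Theta}D_x(s^2D_xw)=(\partial+\bar b)(\partial-b)\phi,\qquad s^{1/2}e^{i\Theta}D_tw=\phi_t-\Big(iU+\frac{s_zz_t}s\Big)\phi .$$
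Thus (\ref{weq}) becomes
$$\phi_t-2\im b\,\partial\phi=i\partial^2\phi+i\Big(U-|b|^2-\partial b-\frac{is_zz_t}s\Big)\phi+s^{1/2}e^{i\Theta}D_x(e^\mu Z).$$
When (\ref{gen}) is inserted in the last two terms of the bracket, $z_{xx}$ cancels:
\begin{equation}\label{cancel}
\partial b+\frac{is_zz_t}s=H+\frac{is_zZ}s,\qquad H=s(s_{zz}-2\mu_zs_z)z_x^2+ss_{z\bar z}|z_x|^2 .
\end{equation}
Since $\partial_t=L^{-2}\partial_\tau+Y_t\partial_y$, the equation in (\ref{model}) holds with
\begin{gather*}
B=2L\im b-L^2Y_t,\qquad\cT=L^2(\partial_t-2\im b\,\partial),\qquad\beta=L^2\im H,\\
V=L^2(U-|b|^2-\re H),\qquad G=L^2\big(s^{-1}s_zZ\phi+s^{1/2}e^{i\Theta}D_x(e^\mu Z)\big).
\end{gather*}
As $s_{z\bar z}$ is real and $z_x=e^{-\nu-i\Theta}\phi$, the function $\beta$ has the form $\re(c_1\phi^2)$. Each of $z_y$, $\Theta_y$ and $G$ is a coefficient times $\phi$ plus a coefficient times $\bar\phi$. This gives the bounds on $G$, $G_y$, $c_y$ and $c_{yy}$.

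Next, $\partial_yY_t=\partial_t\log Y_x=-s_t/s-L_t/L$. The imaginary part of (\ref{cancel}) then yields
\begin{equation}\label{By}
B_y=L^2\Big(2\partial\im b+\frac{s_t}s+\frac{L_t}L\Big)=2\beta+2L^2s^{-1}\re(s_zZ)+LL_t .
\end{equation}
On the circle $B$ is periodic, and integrating (\ref{By}) shows that $L_t=O(1)$. This proves the first formula in (\ref{BV}). For the second, we compute
$$U_x=-4\nu_{z\bar z}\im(\bar z_xz_t)=-2\nu_{z\bar z}s^2e^{-2\mu}(m/s)_x-4\nu_{z\bar z}\im(\bar z_xZ),$$
and we note that $|b|^2+\re H=c'm+\re(c''\phi^2)$, with $c'$ real of charge $0$ and $c''$ of charge $-2$.

Finally, $\cT L$, $\cT z$ and $\cT\Theta-V$ are all $O(1+|\phi|^2+|\phi_y|)$, by (\ref{gen}) and the definitions of $U$ and $V$. This completes (\ref{coef}).
\end{proof}

The functions $B$ and $V$ need not be bounded. Only their derivatives and differences will occur, and (\ref{BV}) gives
\begin{equation}\label{diff}
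|B^h-B|\lesssim1+|h|,\qquad|V^h-V|\lesssim(1+|h|)N .
\end{equation}
We shall use the rules
\begin{equation}\label{rules}
\begin{gathered}
\cT(f_y)=(\cT f)_y+B_yf_y,\qquad\cT(f^h)=(\cT f)^h+(B^h-B)f^h_y,\\
\frac d{d\tau}\int f\,dy=\int(\cT f-B_yf)\,dy .
\end{gathered}
\end{equation}
The last one is checked in the variables $(t,x)$, where $\cT$ has bounded coefficients, by means of the first equality in (\ref{By}).

\subsection{Bilinear and quartic estimates.}

In this subsection $J=[\tau_1,\tau_2]$ is an interval on which $N(\tau)\le\bar N$, where $\bar N\ge2$, and
$$X=\bar N+|J|\,\bar N^2 .$$

\begin{lemma}\label{mor}
For every $h\in\R$,
\begin{equation}\label{bil}
\int_J\Big(\|(\phi\,\overline{\phi^h})_y\|_2^2+\|\phi_y\phi^h-\phi\phi^h_y\|_2^2\Big)d\tau\lesssim(1+|h|)X .
\end{equation}
Moreover,
\begin{equation}\label{err}
\int_J(N^2+A^3N)\,d\tau\lesssim X .
\end{equation}
\end{lemma}

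\begin{proof}
From (\ref{model}), (\ref{BV}) and (\ref{rules}) we obtain
$$m_\tau=(Bm-2p)_y+e,\qquad\cT p=\Big(\frac12m_{yy}-2|\phi_y|^2\Big)_y+S,$$
where $|e|\lesssim m$ and $S=(B_y+2\beta)p+V_ym+\im(\bar G\phi_y+\bar\phi G_y)$. By (\ref{AN}),
$$\|S\|_1+\|B_yp\|_1\lesssim A^2N+A^3\lesssim N^2 .$$
Define
$$\cM=\int_0^1(r-1)\,m^r\,dr,\qquad\tilde m=\int_0^1m^r\,dr,$$
where $m^r$ is the translate of $m$. Both functions are $O(1)$. Also $\cM_y=m-\tilde m$ and $|\tilde m_y|\le2A^2$. Since $\cT(m^r)=\partial_r\big((B^r-B)m^r-2p^r\big)+e^r$, an integration by parts in $r$ gives $\cT\cM=-2p+O(N)$. By (\ref{diff}) and (\ref{rules}),
$$\cT(\cM^h)=-2p^h+O\big((1+|h|)N\big).$$

Let $I_h=\int\cM^hp\,dy$, so that $|I_h|\lesssim N$. The preceding formulas give
\begin{align*}
\frac{dI_h}{d\tau}&=-2\int pp^h-\int(m^h-\tilde m^h)\Big(\frac12m_{yy}-2|\phi_y|^2\Big)+O\big((1+|h|)N^2\big)\\
&=\int\Big(\frac12m_ym_y^h+2m^h|\phi_y|^2-2pp^h\Big)+O\big((1+|h|)N^2\big).
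\end{align*}
Because $\bar\phi\phi_y=\frac12m_y+ip$, we have the pointwise identities
\begin{align*}
|(\phi\overline{\phi^h})_y|^2&=m^h|\phi_y|^2+m|\phi_y^h|^2+\tfrac12m_ym_y^h-2pp^h,\\
|\phi_y\phi^h-\phi\phi_y^h|^2&=|(\phi\overline{\phi^h})_y|^2-m_ym_y^h .
\end{align*}
The first shows that
$$\frac d{d\tau}(I_h+I_{-h})=2\|(\phi\overline{\phi^h})_y\|_2^2+O\big((1+|h|)N^2\big).$$
Integration over $J$ bounds the first term of (\ref{bil}). The case $h=0$ is $\int_J\|m_y\|_2^2\,d\tau\lesssim X$, and the second identity now bounds the second term. Lastly, (\ref{err}) follows from $A^3N\le A^6+N^2$ and (\ref{AN}).
\end{proof}

The next lemma is the central estimate of the paper.

\begin{lemma}\label{quart}
If $c$ is a coefficient of charge $-2$, then
$$\Big|\int_J\!\int c\,|\phi|^2\phi_y^2\,dy\,d\tau\Big|+\Big|\int_J\!\int c\,\phi^2|\phi_y|^2\,dy\,d\tau\Big|\lesssim X\log\bar N .$$
\end{lemma}

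\begin{proof}
Let $\psi=\bar c\phi$. By (\ref{coef}), $\|\psi\|_2\lesssim1$ and $\|\psi_y\|_2\lesssim N$. For $\xi=(\xi_1,\xi_2,\xi_3)\in\R^3$ write $\xi_4=\xi_1+\xi_2+\xi_3$, and define
$$\Lambda[\sigma]=\int\sigma(\xi)\,\hat\phi(\xi_1)\hat\phi(\xi_2)\hat\phi(\xi_3)\,\overline{\hat\psi(\xi_4)}\,d\xi .$$
On the circle this is a sum over $\xi\in(\vartheta+2\pi\mathbb Z)^3$; note that the frequencies of $\psi$ lie in $3\vartheta+2\pi\mathbb Z$. We normalize so that
$$\Lambda[e^{ih\cdot\xi}]=\int\phi^{h_1}\phi^{h_2}\phi^{h_3}\bar\psi\,dy,\qquad h\in\R^3 .$$
Consider the quadratic forms
$$P_0=|\xi|^2-\xi_4^2,\qquad P_1=\xi_1^2-\xi_2^2,\qquad P_2=\xi_2^2-\xi_3^2 .$$
Symmetrizing in $\xi_1,\xi_2,\xi_3$ and using $|c_y|\lesssim|\phi|$, we find
\begin{equation}\label{two}
\int c|\phi|^2\phi_y^2=\frac16\Lambda[P_0],\qquad\int c\phi^2|\phi_y|^2=\frac13\Lambda\big[|\xi|^2-P_0\big]+O(A^3N).
\end{equation}

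\emph{Step 1: multiples of $P_0,P_1,P_2$.} If $\sigma(\xi)=\int e^{ih\cdot\xi}d\varrho(h)$ for a complex measure $\varrho$ on $\R^3$, put $\|\sigma\|_*=\int(1+|h|)\,d|\varrho|$. This norm is submultiplicative. We claim that, for $\sigma$ independent of $\tau$,
\begin{equation}\label{claim}
\Big|\int_J\Lambda[P_j\sigma]\,d\tau\Big|\lesssim\|\sigma\|_*X,\qquad j=0,1,2 .
\end{equation}
It suffices to take $\sigma=e^{ih\cdot\xi}$. By Lemma \ref{red}, (\ref{diff}) and (\ref{rules}),
$$\|(\cT-i\partial_y^2-iV)\phi^{h_l}\|_2\lesssim(1+|h|)N,\qquad\|(\cT-i\partial_y^2-3iV)\psi\|_2\lesssim AN .$$
The terms containing $V$ cancel in $\cT(\phi^{h_1}\phi^{h_2}\phi^{h_3}\bar\psi)$. Any product of three of the four factors is $O(A^2)$ in $L^2$, and $|B_y|\lesssim A^2$. Hence
$$\frac d{d\tau}\Lambda[e^{ih\cdot\xi}]=-i\Lambda[P_0e^{ih\cdot\xi}]+O\big((1+|h|)A^3N\big).$$
Since $|\Lambda[e^{ih\cdot\xi}]|\lesssim A^2\lesssim\bar N$, the case $j=0$ follows from (\ref{err}). For $j=1$, an integration by parts gives
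$$\Lambda[P_1e^{ih\cdot\xi}]=\int\big(\phi_y^{h_1}\phi^{h_2}-\phi^{h_1}\phi_y^{h_2}\big)\,(\phi^{h_3}\bar\psi)_y\,dy .$$
Here $\|(\phi^{h_3}\bar\psi)_y\|_2\lesssim\|(\phi^{h_3}\bar\phi)_y\|_2+A^2$, so (\ref{bil}) applies to both factors. The case $j=2$ is the same.

\emph{Step 2: decomposition of $|\xi|^2$.} The forms $P_0,P_1,P_2$ have no common zero in $\R^3\setminus\{0\}$. Indeed, if $|\xi_1|=|\xi_2|=|\xi_3|=r>0$, then $\xi_4^2$ equals $r^2$ or $9r^2$, whereas $|\xi|^2=3r^2$. Therefore
$$|\xi|^2=\sum_{j=0}^2P_j\sigma_j,\qquad\sigma_j=\frac{|\xi|^2P_j}{P_0^2+P_1^2+P_2^2},$$
and each $\sigma_j$ is smooth away from the origin and homogeneous of degree zero.

Fix an even function $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Let $\lambda$ be a power of $2$ with $\bar N^3\le\lambda\le2\bar N^3$. Write
$$1=\chi(|\xi|)+\chi_{\rm mid}+\chi_{\rm hi},\qquad\chi_{\rm hi}=1-\chi(|\xi|/\lambda^2).$$
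The symbol $\sigma_j\chi_{\rm mid}$ is a sum of $2\log_2\lambda$ dilates $\tilde\sigma_j(2^{-n}\xi)$, $n\ge1$, of a fixed function $\tilde\sigma_j\in C_c^\infty(\R^3)$. Thus $\|\sigma_j\chi_{\rm mid}\|_*\lesssim\log\bar N$.

With $\chi_l=\chi(\xi_l/\lambda)$, we split $\chi_{\rm hi}=\eta_1+\eta_2+\eta_3+\eta_4$, where
$$\eta_l=\chi_{\rm hi}\,\chi_l\prod_{n<l}(1-\chi_n)\quad(l=1,2,3),\qquad\eta_4=\chi_{\rm hi}\prod_{n=1}^3(1-\chi_n).$$
These symbols satisfy $\|\eta_l\|_*\lesssim1$. We arrive at
\begin{equation}\label{dec}
|\xi|^2=\sum_{j=0}^2P_j\sigma_j\chi_{\rm mid}+\sum_{l=1}^3\big(|\xi|^2-3\xi_l^2\big)\eta_l+r(\xi),
\end{equation}
where $r=|\xi|^2\chi(|\xi|)+3\sum_{l\le3}\xi_l^2\eta_l+|\xi|^2\eta_4$. Each $|\xi|^2-3\xi_l^2$ is a linear combination of $P_1$ and $P_2$. By (\ref{claim}), the two sums in (\ref{dec}) contribute $O(X\log\bar N)$ to $\int_J\Lambda[|\xi|^2]\,d\tau$.

\emph{Step 3: the remainder.} On the support of $\eta_l$, $l\le3$, we have $\xi_l^2\le4\lambda^2\le4\lambda^{-2}|\xi|^2$. So
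$$|r(\xi)|\lesssim1+\lambda^{-2}|\xi|^2+|\xi|^2\,\mathbf 1\{|\xi_1|,|\xi_2|,|\xi_3|\ge\lambda\}.$$
The Cauchy--Schwarz inequality gives, uniformly in $\vartheta$,
$$\|\hat\phi\|_1+\|\hat\psi\|_1\lesssim N^{1/2},\qquad\|\hat\phi\,\mathbf 1_{|\cdot|\ge\lambda}\|_1\lesssim\lambda^{-1/2}N .$$
Now $|\xi|^2$ is at most a constant times the product of the two largest of $|\xi_1|,\dots,|\xi_4|$. We apply Young's inequality, with these two factors in $L^2$ and the other two in $L^1$. At least one of the latter has its frequency among $\xi_1,\xi_2,\xi_3$. This yields
$$|\Lambda[r]|\lesssim N+\lambda^{-2}N^3+\lambda^{-1/2}N^{7/2}\lesssim\bar N^2 .$$
Hence $|\int_J\Lambda[|\xi|^2]\,d\tau|\lesssim X\log\bar N$. The lemma follows from (\ref{two}), (\ref{err}) and (\ref{claim}) with $\sigma=1$.
\end{proof}

\begin{lemma}\label{incr}
We have $\|\phi_y(\tau_2)\|_2^2-\|\phi_y(\tau_1)\|_2^2=O(X\log\bar N)$.
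\end{lemma}

\begin{proof}
By (\ref{model}) and (\ref{rules}),
$$\frac12\frac d{d\tau}\|\phi_y\|_2^2=\int\Big[\Big(\frac12B_y+\beta\Big)|\phi_y|^2+\frac12\beta_ym_y+V_yp+\re(\bar\phi_yG_y)\Big]dy .$$
We insert (\ref{BV}) and $\beta_y=2\re(c_1\phi\phi_y)+O(|\phi|^3)$. The real quantities $m_y$ and $p$ are linear combinations of $\bar\phi\phi_y$ and $\phi\bar\phi_y$. So there are coefficients $c_3,c_4$ of charge $-2$, linear in $c_1,c_2$, such that
$$\frac12\frac d{d\tau}\|\phi_y\|_2^2=\int c_0m_yp+\re\int\big(c_3|\phi|^2\phi_y^2+c_4\phi^2|\phi_y|^2\big)+O(N^2+A^3N).$$
For the first term we use $\cT m=-2p_y+O(A^2m)$ and (\ref{coef}), which give
$$\frac d{d\tau}\int c_0|\phi|^4=4\int c_0m_yp+O(N^2+A^3N),\qquad\int c_0|\phi|^4=O(N).$$
It remains to integrate over $J$ and to apply (\ref{err}) and Lemma \ref{quart}.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{t1}:}
Let $n_0$ be an integer with $2^{n_0}\ge N(0)$. For $n\ge n_0$ let $\theta_n$ be the first value of $\tau$, if there is one, at which $N=2^n$. Lemma \ref{incr} on $[\theta_n,\theta_{n+1}]$, with $\bar N=2^{n+1}$, gives
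$$4^n\le Cn\big(2^n+4^n(\theta_{n+1}-\theta_n)\big).$$
If $n_0$ also exceeds a fixed constant, then $\theta_{n+1}-\theta_n\ge c/n$ for some $c>0$, and so $\theta_n\ge c\log(n/n_0)$. Therefore
$$\log_2N(\tau)\le1+n_0e^{\tau/c}.$$
By (\ref{phi}), $N$ is comparable to $1+\|z_{xx}\|_2$, and $\tau$ is comparable to $t$. This proves (\ref{growth}). In particular $A$ is bounded on bounded time intervals.

Now let $j\ge2$ and differentiate (\ref{model}) $j$ times. By the formulas for $B_y$, $V_y$, $\beta$ and $G$ in the proof of Lemma \ref{red}, the function $(\cT-i\partial_y^2-iV)\partial_y^j\phi$ is a finite sum of terms of the following form: a bounded function times a product of one or more factors $\partial_y^l\phi$, $\partial_y^l\bar\phi$, whose orders $l\ge0$ add up to at most $j$. The bounded functions involve at most $j+1$ derivatives of $Z$. By the Gagliardo--Nirenberg inequalities, each term has $L^2$ norm at most $C_j(A)\|\phi\|_{H^j}$. Since $|B_y|\lesssim A^2$, we get
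$$\frac d{d\tau}\|\phi\|_{H^j}^2\le C_j(A)\|\phi\|_{H^j}^2 .$$
The same product estimate shows that $\|\phi\|_{H^j}$ and $\|z_x\|_{H^j}$ are comparable when $A$ is bounded. Gronwall's inequality with $j=k-1$ gives the last assertion of the theorem.

By Lemma \ref{local}, $\|z_x\|_2$ is bounded on every bounded interval of existence. Hence so is $\|z_x\|_{H^2}$, and Lemma \ref{local} shows that the solution is global and unique.\qed

\section{Up to the threshold: Proof of Theorem \ref{t2}.}\label{s3}

This section transfers Theorem \ref{t1} to (\ref{nls}). The reduction works for the more general equation
\begin{equation}\label{gnls}
iu_t+u_{xx}+\ell'(|u|^2)\,\ell(|u|^2)_{xx}\,u+f(|u|^2)u=0,
\end{equation}
where $\ell$ and $f$ are real and smooth on $[0,\infty)$.

\begin{lemma}\label{crit}
Let $\alpha(\rho)=\sqrt{1+2\rho\ell'(\rho)^2}$ and $\gamma(\rho)=\int_0^\rho\frac{\alpha(r)-1}{2r}dr$. The map $u\mapsto z=e^{\gamma(|u|^2)}u$ is a diffeomorphism of $\C$, and it transforms (\ref{gnls}) into (\ref{gen}) with
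$$s^2=\alpha(|u|^2),\qquad\mu=-\gamma(|u|^2),\qquad Z=if(|u|^2)z .$$
Every $u_0\in H^\infty$ generates a unique maximal solution $u\in C([0,T^*);H^\infty)$ of (\ref{gnls}). If $T^*<\infty$, then $\sup_{t<T^*}\|u(t)\|_\infty=\infty$.
\end{lemma}

\begin{proof}
Put $\rho=|u|^2$. The function $|z|^2=\rho e^{2\gamma(\rho)}$ has derivative $\alpha e^{2\gamma}\ge1$, so the map is a diffeomorphism. Where $u=\sqrt\rho\,e^{i\theta}\ne0$, equation (\ref{gnls}) reads
$$\rho_t+2(\rho\theta_x)_x=0,\qquad\theta_t+\theta_x^2=K\rho_{xx}+\frac12K'\rho_x^2+f,\qquad K=\frac1{2\rho}+\ell'^2 .$$
Let $\zeta(\rho)=\log|z|$. Then $\zeta'=\alpha/(2\rho)$ and $K=2\rho\zeta'^2$, and the system becomes
$$\zeta_t=-\alpha\theta_{xx}-2\zeta_x\theta_x,\qquad\theta_t=\alpha\zeta_{xx}+\zeta_x^2-\theta_x^2+f .$$
For $z=e^{\zeta+i\theta}$ this says that $z_t=i\alpha z_{xx}+i(1-\alpha)z_x^2/z+ifz$. Since $\mu=\frac12\log\rho-\zeta$, we have $2\mu_z=(1-\alpha)/(\alpha z)$, and we obtain (\ref{gen}). The computation is an identity between continuous functions of $(u,u_x,u_{xx})$, so it also holds where $u=0$.

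We may modify $s,\mu,Z$ outside any given disc so that Theorem \ref{t1} applies. The resulting global solution stays in $L^2$, because $Z(0)=0$. It solves (\ref{gnls}) for as long as it stays in the disc. Together with uniqueness, this proves the remaining assertions.
\end{proof}

For the $H^1$ bound we follow \cite{ZZ} and isolate the part of the critical energy that depends only on the density. For $\rho\ge0$ with $\int\rho\,dx=M>0$, set
$$\mathcal F(\rho)=\int\rho_x^2\,dx-\frac{a_*}{2M^2}\int\rho^4dx .$$

\begin{lemma}\label{coer}
{\rm(i)} $\mathcal F(\rho)\ge0$ if $\K=\R$, and $\mathcal F(\rho)\ge-CM^2$ if $\K=\T$.

{\rm(ii)} Let $q=6$, $a>0$ and $R>0$. There are $\varepsilon>0$ and $R_1$ such that every smooth solution of (\ref{nls}) with $\|u_0\|_{H^1}\le R$ and $aM^2\le(1+\varepsilon)a_*$ satisfies $\|u_x(t)\|_2\le R_1$ on its interval of existence.
\end{lemma}

\begin{proof}
(i) On the line this is (\ref{nagy}). On the circle we may assume $M=1$ by homogeneity. Let $d=\min\rho\in[0,1]$. We cut the circle at a minimum point, extend $\rho-d$ by zero, and apply (\ref{nagy}). Since $\rho^4\le(\rho-d)^4+4d\rho^3$ and $1-(1-d)^2\ge d$, we get
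$$\mathcal F(\rho)\ge d\Big(\|\rho_x\|_2^2-2a_*\int\rho^3dx\Big).$$
This is bounded below, because $\int\rho^3dx\le\|\rho\|_\infty^2\lesssim1+\|\rho_x\|_2^{4/3}$.

(ii) Let $\rho=|u|^2$ and $\varepsilon\le1$. We have $\|\rho_x\|_2^2\le4\|u\|_\infty^2\|u_x\|_2^2\le C_R(1+\|u_x\|_2^3)$. By conservation of energy and (i),
$$C_R\ge E(u)\ge\frac12\|u_x\|_2^2+\frac{1+\varepsilon}4\mathcal F(\rho)-\frac\varepsilon4\|\rho_x\|_2^2\ge\frac12\|u_x\|_2^2-C_R-\varepsilon C_R\|u_x\|_2^3 ,$$
after enlarging $C_R$. Choose $R_1>R$ with $\frac12R_1^2>2C_R+1$, and then $\varepsilon$ with $\varepsilon C_RR_1^3\le1$. The continuous function $\|u_x(t)\|_2$ starts below $R_1$ and cannot reach this value.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{t2}:}
Let $u_{0,n}\in H^\infty$ be the Fourier truncations of $u_0$. Their masses and Sobolev norms do not exceed those of $u_0$. Put $f_n(\rho)=a\rho^{q/2}$ if $q$ is an even integer, and $f_n(\rho)=a(\rho+1/n)^{q/2}$ otherwise. By the assumption on $q$, the maps $u\mapsto f_n(|u|^2)u$ are bounded in $C^k$ on bounded sets, uniformly in $n$. Let $u_n$ be the solution of (\ref{gnls}) with $\ell(\rho)=\rho$, $f=f_n$ and datum $u_{0,n}$. It conserves its mass and the energy
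$$\frac12\|\partial_xu_n\|_2^2+\frac14\|\partial_x\rho_n\|_2^2-\frac12\int F_n(\rho_n)\,dx,\qquad\rho_n=|u_n|^2,\quad F_n(\rho)=\int_0^\rho f_n .$$

We claim that $\|u_n(t)\|_{H^1}$ is bounded uniformly in $n$ and $t$. This is clear if $a\le0$. If $q<6$, it follows from
$$\int F_n(\rho_n)\,dx\lesssim1+\|\rho_n\|_\infty^{q/2}\lesssim1+\|\partial_x\rho_n\|_2^{q/3}.$$
In the remaining case it is Lemma \ref{coer} (ii).

Hence all $u_n$ take values in a fixed disc, and they are global by Lemma \ref{crit}. We cut off the coefficients outside a larger disc and apply Theorem \ref{t1}. This gives the stated $H^2$ bound, and a bound in $L^\infty(-T,T;H^k)$ for each $T$, both uniform in $n$. By the equation, $\partial_tu_n$ is bounded in $L^\infty(-T,T;H^{k-2})$. A subsequence converges locally to a solution $u$ of (\ref{nls}) with the same bounds, and $u\in C(\R;H^{k-1})$ by interpolation. Uniqueness follows from the change of unknown in Lemma \ref{crit} and from Lemma \ref{local} (ii).\qed

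\section{Above the threshold: Proof of Theorem \ref{t3}.}\label{s4}

Throughout this section $q=6$ and $a>0$. We need a localized virial inequality. Here the left-over term $\int|u_x|^2$ is useful once more, since it absorbs the localization errors.

Let $\Psi$ be smooth, concave and nondecreasing, with $\Psi(r)=r$ for $r\le1/64$ and $\Psi$ constant for $r\ge1/16$. Set $\omega(x)=\Psi(x^2)$, where $\T$ is identified with $[-\frac12,\frac12]$. Then $\eta=2-\omega''$ is nonnegative and vanishes for $|x|\le\frac18$. Since $\eta''$ is bounded, $\sqrt\eta$ is Lipschitz. For a smooth solution put
$$\rho=|u|^2,\qquad W(t)=\int\omega\rho\,dx,\qquad M_{\rm out}(t)=\int_{|x|\ge1/8}\rho\,dx\le64\,W(t).$$

\begin{lemma}\label{vir}
There is $C_0=C_0(a,M)$ such that $W''\le24E(u_0)+C_0$ whenever $9aM_{\rm out}^2\le4$.
\end{lemma}

\begin{proof}
Let $j=\im(\bar uu_x)$. Equation (\ref{nls}) gives $\rho_t=-2j_x$ and
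$$j_t=\Big(\frac12(\rho+\rho^2)_{xx}-2|u_x|^2-\frac32\rho_x^2+\frac{3a}4\rho^4\Big)_x .$$
Hence $W'=2\int\omega'j$, and
$$W''=24E-4\|u_x\|_2^2-\int\eta\Big(4|u_x|^2+3\rho_x^2-\frac{3a}2\rho^4\Big)-\int\omega''''(\rho+\rho^2).$$
The function $\sqrt\eta\,\rho^{3/2}$ vanishes at $0$, so it is at most $\frac32M_{\rm out}^{1/2}\|\sqrt\eta\,\rho_x\|_2+C\int\rho^{3/2}$. Consequently
$$\int\eta\rho^4\le M_{\rm out}\|\eta\rho^3\|_\infty\le\frac92M_{\rm out}^2\int\eta\rho_x^2+C\|\rho\|_\infty .$$
If $9aM_{\rm out}^2\le4$, we obtain $W''\le24E-4\|u_x\|_2^2+C(1+\|\rho\|_\infty)$. The lemma follows, since $\|\rho\|_\infty\lesssim1+\|u_x\|_2$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{t3}:}
Part (i) is proved exactly as Theorem \ref{t2}, because Lemma \ref{coer} (ii) allows $aM^2\le(1+\varepsilon)a_*$.

For (ii), note that $v_*$ vanishes quadratically at the ends of its support, so $\sqrt{v_*}\in H^1(\R)$. We approximate a multiple of $\sqrt{v_*}$ in $H^1$. As $aM^2>a_*$, this gives a real $\varphi\in C_c^\infty(\R)$ of mass $M$ with
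$$\frac14\int\big((\varphi^2)_x\big)^2-\frac a8\int\varphi^8<0 .$$
Take $u_0=\lambda^{1/2}\varphi(\lambda x)$ with $\lambda$ large. The quantity above scales like $\lambda^3$, while $\int|u_0'|^2$ scales like $\lambda^2$. So $E(u_0)\to-\infty$ as $\lambda\to\infty$. Also $W(0)\to0$ and $W'(0)=0$. Fix $\lambda$ such that $24E(u_0)+C_0\le-1$ and $9a(64W(0))^2<4$.

By Lemma \ref{vir} and continuity, $W$ is nonincreasing and $W''\le-1$ on the whole interval $[0,T^*)$. Since $W\ge0$, we have $T^*<\infty$. The solution is unbounded by Lemma \ref{crit}.\qed

\section{The Euler--Korteweg system: Proof of Theorem \ref{t4}.}\label{s5}

In this last section we write (\ref{ek}) in the form (\ref{gen}), using a primitive of the complex velocity of \cite{BDD}.

\medskip
\noindent\textbf{Proof of Theorem \ref{t4}:}
On the circle $\int v\,dx$ is conserved, and after a Galilean transformation it is zero. So in both cases $v=\theta_x$ for a function $\theta$ on $\K$. Adding a function of $t$ to $\theta$, we may assume that
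$$\theta_t+\frac12\theta_x^2+g(\rho)=\kappa\rho_{xx}+\frac12\kappa'\rho_x^2 .$$
Let $\zeta'(\rho)=\sqrt{\kappa/\rho}$ and $z=\zeta(\rho)+i\theta$. Since $\kappa=\rho\zeta'^2$, the right-hand side equals $\sqrt{\rho\kappa}\,\zeta_{xx}+\frac12\zeta_x^2$. The continuity equation becomes $\zeta_t=-\sqrt{\rho\kappa}\,\theta_{xx}-\zeta_x\theta_x$. Thus (\ref{ek}) is equivalent to
$$z_t=i\sqrt{\rho\kappa}\,z_{xx}+\frac i2z_x^2-ig(\rho).$$
This is (\ref{gen}) with $s^2=\sqrt{\rho\kappa}$, $\mu=\frac12\log\rho$ and $Z=-ig(\rho)$.

These coefficients depend only on $\re z$. After a modification outside any given compact range of densities, they satisfy the hypotheses of Theorem \ref{t1}. The resulting global solution solves (\ref{ek}) while its density stays in that range, and $\rho-\bar\rho$ stays in $L^2$ by the continuity equation. Together with uniqueness, this proves local existence and the first assertion.

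For the second assertion, take $\bar\rho$ to be the mean of $\rho_0$ if $\K=\T$, and let $\Pi(\rho)=\int_{\bar\rho}^\rho(g(r)-g(\bar\rho))\,dr\ge0$. The energy
$$\int\Big(\frac12\rho v^2+\frac12\kappa(\rho)\rho_x^2+\Pi(\rho)\Big)dx$$
is conserved. At each time, every point $x$ lies within a fixed distance $D$ of a point $x'$ where $|\rho-\bar\rho|\le\bar\rho/2$. On the circle this follows from conservation of mass. On the line it holds because $\Pi$ is bounded below by a positive constant where $|\rho-\bar\rho|>\bar\rho/2$. Therefore
$$\Big|\int_{\rho(x')}^{\rho(x)}\sqrt{\kappa(r)}\,dr\Big|\le D^{1/2}\,\|\sqrt\kappa\,\rho_x\|_2\le C .$$
By the assumption on $\kappa$, the density stays in a compact subset of $(0,\infty)$. Hence $T^*=\infty$.\qed

\end{document}
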